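\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newcommand{\nC}{\mathbb{C}}
\newcommand{\nQ}{\mathbb{Q}}
\newcommand{\nZ}{\mathbb{Z}}
\newcommand{\nP}{\mathbb{P}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sI}{\mathscr{I}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\tw}[1]{\langle #1\rangle}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Tor}{Tor}

\newtheorem{introthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{BL}{Theorem of Bangere and Lacini}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}
\title[Relative Syzygies and Mukai's Conjecture]{A Vanishing Theorem for Relative Syzygies and Mukai's Conjecture for Finite Maps to Abelian Varieties}
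\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f:X\to A$ be a finite morphism from a smooth projective variety to an abelian variety, and let $\Theta$ be an ample line bundle on $A$. We first prove a generic vanishing theorem for the relative syzygies of $\omega_X$ over $A$, with no condition on the ramification of $f$. We then deduce that $\omega_X\otimes f^*\Theta^m$ satisfies property $N_p$ for $m\geq p+3$, and that its section ring is Koszul for $m\geq4$. This proves Mukai's conjecture for these polarizations, with an optimal bound that is independent of the dimension. We also treat finite morphisms to $A\times\nP^r$.
\end{abstract}
\maketitle

\section{Introduction}

\noindent All varieties in this paper are defined over $\nC$. Let $B$ be an ample and globally generated line bundle on a projective variety $X$, and let $R(B)=\bigoplus_{j\geq0}H^0(X,B^j)$ be its section ring. The syzygies of this ring are computed by the Koszul cohomology groups $K_{i,q}(X,B)$ of Green \cite{Green}. One says that $B$ satisfies \emph{property $N_p$} if $K_{i,q}(X,B)=0$ for $i\leq p$ and $q\geq2$. Thus $N_0$ says that $B$ gives a projectively normal embedding, and $N_1$ adds that the ideal of $X$ is generated by quadrics.

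Mukai's conjecture (see \cite[\S4]{EL}) predicts that if $X$ is smooth of dimension $n$ and $D$ is ample, then $\omega_X\otimes D^m$ satisfies $N_p$ for $m\geq n+2+p$. Ein and Lazarsfeld \cite{EL} proved it for very ample $D$, and Bangere and Lacini \cite{BL} proved it for ample and globally generated $D$. For arbitrary $D$ it has recently been disproved in every dimension at least two \cite{Counter}. The problem is therefore to determine for which polarizations with base points it holds.

The basic positive case is that of abelian varieties. Extending results of Koizumi \cite{Koizumi} and Kempf \cite{Kempf}, Pareschi \cite{Pareschi} proved Lazarsfeld's conjecture that $\Theta^m$ satisfies $N_p$ for every ample $\Theta$ and every $m\geq p+3$. Now let $f:X\to A$ be a finite morphism to an abelian variety. Since $\Theta^2$ is globally generated, \cite{BL} gives $N_p$ for $\omega_X\otimes f^*\Theta^{2(n+1+p)}$, which is about twice Mukai's bound. We show that Pareschi's bound holds for every such $X$.

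\begin{introthm}\label{intro:main}
Let $f:X\to A$ be a finite morphism from a smooth projective variety to an abelian variety. Let $\Theta$ be an ample line bundle on $A$ and let $N$ be a nef line bundle on $X$. Then
$$\omega_X\otimes N\otimes f^*\Theta^m$$
satisfies property $N_p$ for $m\geq p+3$, and its section ring is Koszul for $m\geq4$.
\end{introthm}

In particular Mukai's conjecture holds for $(X,f^*\Theta)$. The morphism need not be surjective, and it may have arbitrary ramification. Both bounds are optimal in every dimension (Example \ref{ex:sharp}). We in fact prove that Caucci's criterion \cite{Caucci} for $N_p$ on abelian varieties, which refines Pareschi's theorem, remains valid on $X$; see Theorem \ref{thm:abelian}. The method also allows a projective factor in the target.

\begin{introthm}\label{intro:product}
Let $f:X\to A\times\nP^r$ be a finite morphism from a smooth projective variety, and let $\Theta$ and $N$ be as above. Then
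$$\omega_X\otimes N\otimes f^*(\Theta^m\boxtimes\sO(d))$$
satisfies property $N_p$ for $m\geq p+3$ and $d\geq r+1+\max\{p,1\}$.
\end{introthm}

The main idea is to separate the syzygies into those coming from the base and those along the fibres of $f$. The first kind is controlled by the techniques of Jiang and Pareschi \cite{JP} and Caucci \cite{Caucci}. The second kind lives on the fibre powers of $X$ over $A$, which may be nonreduced when $f$ ramifies. For these we prove the following vanishing theorem, which contains generic vanishing for $f_*\omega_X$ as a special case.

\begin{introthm}\label{intro:gv}
Let $f:X\to A$ and $N$ be as in Theorem \ref{intro:main}, and set $B=\omega_X\otimes N$. Let $K_B$ be the fibre, in the derived category, of the evaluation map $Lf^*f_*B\to B$. Then $Rf_*(\wedge^sK_B\otimes B^j)$ is a GV complex for all $s\geq0$ and $j\geq1$.
\end{introthm}

GV complexes are defined in Section 2. To prove Theorem \ref{intro:gv}, we pull $X$ back by multiplication by a large integer $k$ on $A$ and apply the theorem of Bangere and Lacini to the resulting \'etale cover. The twist which their theorem requires depends on $n$, but measured on $A$ it is divided by $k^2$, so it disappears in the limit. An induction on $s$ then isolates the relative syzygies.

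Our results concern polarizations pulled back from the target. For an arbitrary ample line bundle on $X$ they give no bound in terms of $n$ and $p$ alone. Some restriction is needed for Mukai's bound: the surface in \cite{Counter} is the product of a curve of genus two and an elliptic curve, and so embeds in an abelian variety.

\section{Generic vanishing for complexes}

\noindent In this section we set up the positivity on abelian varieties that we need. For sheaves the material goes back to Hacon \cite{Hacon}, Pareschi and Popa \cite{PP}, and Jiang and Pareschi \cite{JP}. Since we need it for complexes, we include the proofs.

From now on, a complex is an object of the bounded derived category of coherent sheaves on a smooth projective variety, and $f^*$, $f_*$ and $\otimes$ are derived. The \emph{fibre} of a morphism is its cone shifted by $[-1]$. We call a complex $F$ on $X$ \emph{acyclic} if $H^i(X,F)=0$ for all $i>0$. We write $M(F)$ for the fibre of the evaluation map $R\Gamma(X,F)\otimes\sO_X\to F$.

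Let $A$ be an abelian variety of dimension $g$, and let $k_A$ be multiplication by $k$. A complex $F$ on $A$ is \emph{IT} if $F\otimes\alpha$ is acyclic for all $\alpha\in\Pic^0(A)$. If $\mu$ is an isogeny onto $A$, then $\mu_*\sO$ is a direct sum of elements of $\Pic^0(A)$, and $\mu^*$ is surjective on $\Pic^0$. Hence $F$ is IT if and only if $\mu^*F$ is. So the following definition is independent of choices.

\begin{definition}
Let $\lambda\in\NS(A)_{\nQ}$. We say that $F\tw{\lambda}$ is \emph{IT} if $k_A^*F\otimes P$ is IT, where $k\geq1$ and $P$ is a line bundle of class $k_A^*\lambda=k^2\lambda$. We say that $F\tw{\lambda}$ is \emph{GV} if $F\tw{\lambda+\eta}$ is IT for every ample $\eta\in\NS(A)_\nQ$.
\end{definition}

For fixed $\lambda$, both properties are preserved by extensions, by direct summands and by the shift $[1]$.

\begin{lemma}\label{lem:gv}
\begin{enumerate}
\item If $F\tw{\lambda}$ and $F'\tw{\lambda'}$ are both IT, or both GV, then so is $(F\otimes F')\tw{\lambda+\lambda'}$.
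\item If $\theta$ is ample and $F\tw{\lambda+\epsilon\theta}$ is IT for arbitrarily small rational $\epsilon>0$, then $F\tw{\lambda}$ is GV.
\item If $F\tw{\lambda}$ is GV, then $F$ has no cohomology sheaves in positive degrees.
\item Let $q:A\times A'\to A$ be the projection, with $A'$ abelian. If $F\tw{\lambda}$ is GV, then so is $(q^*F)\tw{q^*\lambda}$. If $F'\tw{q^*\lambda}$ is IT, then so is $(q_*F')\tw{\lambda}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The GV case follows from the IT case by writing $\eta=\eta/2+\eta/2$. In the IT case, after an isogeny we may assume $\lambda=\lambda'=0$. Let $\sP$ be the Poincar\'e bundle on $A\times\widehat A$, and set
$$T=p_{2*}(p_1^*F\otimes\sP),\qquad T'=p_{2*}(p_1^*F'\otimes\sP^{-1}).$$
By base change and Nakayama's lemma, $T$ and $T'$ lie in degrees $\leq0$. So $T\otimes T'$ has no hypercohomology in degrees $>g$. Let $\delta:A\times A\to A$ be the difference map. Since $p_{1*}\sP=\sO_0[-g]$ by \cite[\S13]{Mumford}, the K\"unneth formula gives
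$$R\Gamma(\widehat A,T\otimes T')=R\Gamma(A\times A,(F\boxtimes F')\otimes\delta^*p_{1*}\sP)=R\Gamma(A,F\otimes F')[-g].$$
Hence $F\otimes F'$ is acyclic. The same applies with $F\otimes\alpha$ in place of $F$.

(2) If $\eta$ is ample, then $\eta-\epsilon\theta$ is ample for small $\epsilon$, so $\sO_A\tw{\eta-\epsilon\theta}$ is IT. Now apply (1).

(3) After an isogeny, $F\otimes P$ is acyclic for every sufficiently ample $P$. Suppose the top cohomology sheaf of $F$ is in degree $i$. Then Serre's theorems give $H^i(F\otimes P)\neq0$ for sufficiently ample $P$, so $i\leq0$.

(4) The first statement follows from (2) and the K\"unneth formula. For the second, choose $P$ of class $k^2\lambda$. By invariance under isogenies, $(k_A\times1)^*F'\otimes q^*P$ is IT. Therefore so is its direct image $k_A^*q_*F'\otimes P$.
\end{proof}

\begin{definition}[{\cite[\S8]{JP}}]
The \emph{basepoint-freeness threshold} of an ample line bundle $L$ on $A$ is
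$$\beta(L)=\inf\{\,b\in\nQ\ |\ \sI_0\tw{bL}\mbox{ is IT}\,\},$$
where $\sI_0$ is the ideal sheaf of the origin.
\end{definition}

Clearly $\beta(L^m)=\beta(L)/m$, and one always has $\beta(L)\leq1$; see \cite[\S8]{JP} or \cite{Caucci}. The next lemma extends to complexes an estimate proved in \cite[\S8]{JP} for $F=L$.

\begin{lemma}\label{lem:kernel}
Let $L$ be ample, and let $0<b<c$ be rational numbers with $b\geq\beta(L)$. If $F\tw{-cL}$ is GV, then $M(F)\tw{\frac{bc}{c-b}L}$ is GV.
\end{lemma}

\begin{proof}
We have $M(F)=p_{1*}(\delta^*\sI_0\otimes p_2^*F)$. Up to an automorphism of $A\times A$, the map $\delta$ is a projection. So Lemma \ref{lem:gv} shows that
$$(\delta^*\sI_0\otimes p_2^*F)\tw{b\,\delta^*L-c\,p_2^*L}$$
is GV. Let $x>bc/(c-b)$ be rational. Then $(x-b)(c-b)>b^2$, so the form $xu^2+cv^2-b(u-v)^2$ is positive definite. Hence the class $x\,p_1^*L+c\,p_2^*L-b\,\delta^*L$ is ample, and $(\delta^*\sI_0\otimes p_2^*F)\tw{x\,p_1^*L}$ is IT. By Lemma \ref{lem:gv}(4), $M(F)\tw{xL}$ is IT. We conclude by Lemma \ref{lem:gv}(2).
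\end{proof}

\section{A vanishing theorem for relative syzygies}

\noindent This section contains the proof of Theorem \ref{intro:gv}. Because we will pass to covers, $X$ is here smooth and projective of pure dimension $n$, but possibly disconnected. We begin with the cohomological criteria for syzygies. For a line bundle $B$ on $X$, put
$$M_B=M(B),\qquad\Phi_B(F)=M(F)\otimes B.$$
If $B$ is acyclic and globally generated, then $M_B$ is the usual kernel bundle.

\begin{lemma}\label{lem:criteria}
Assume that $X$ is connected, that $B$ is ample and globally generated, and that $B^j$ is acyclic for all $j\geq1$.
\begin{enumerate}
\item $B$ satisfies $N_p$ if and only if $\wedge^sM_B\otimes B^j$ is acyclic for all $s\leq p+1$ and $j\geq1$.
\item $R(B)$ is Koszul if and only if $\Phi_B^s(B)$ is acyclic for all $s\geq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both criteria are standard. For (1), use the exact sequences
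$$0\to\wedge^sM_B\otimes B^j\to\wedge^sH^0(B)\otimes B^j\to\wedge^{s-1}M_B\otimes B^{j+1}\to0.$$
They give $H^1(\wedge^sM_B\otimes B^j)=K_{s-1,j+1}(X,B)$, and
$$H^i(\wedge^sM_B\otimes B^j)=H^{i-1}(\wedge^{s-1}M_B\otimes B^{j+1})\quad\mbox{for }i\geq2.$$

For (2), note that $\Phi_B^s(B)$ has the same hypercohomology as
$$B^{\boxtimes(s+1)}\otimes\bigotimes_{a=1}^s\,[\sO\to\sO_{\Delta_{a,a+1}}]$$
on $X^{s+1}$. The diagonals $\Delta_{a,a+1}$ meet transversally, and the terms of this complex have no higher cohomology. Their global sections form the part of internal degree $s+1$ of the reduced bar complex of $R(B)$. Hence
$$H^i(\Phi_B^s(B))=\Tor^{R(B)}_{s+1-i}(\nC,\nC)_{s+1},$$
which proves (2).
\end{proof}

The following result of \cite{BL} is the essential outside input in our proof.

\begin{BL}
Let $W$ be a smooth connected projective variety of dimension $w$, and let $D$ be an ample and globally generated line bundle on $W$. Then $\omega_W\otimes D^m$ satisfies $N_p$ for $m\geq w+1+p$, and its section ring is Koszul for $m\geq w+2$.
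\end{BL}

We need it with an additional twist. The size of $m$ will play no role, so we do not optimize it.

\begin{lemma}\label{lem:twist}
Let $D$ and $N$ be ample line bundles on $X$, with $D$ globally generated. Let $s\geq0$, $m\geq n+s+3$ and $B=\omega_X\otimes N\otimes D^m$. Then $\Phi_B^s(B)$ and $\wedge^sM_B\otimes B^j$ are acyclic for all $j\geq1$.
\end{lemma}

\begin{proof}
Suppose first that $X$ is connected. Let $\pi:W=\nP(\sO_X\oplus N)\to X$ be the bundle of rank one quotients, and choose $k\geq1$ such that $N^k$ is globally generated. Then $D_W=\sO_W(k)\otimes\pi^*D$ is ample and globally generated. By the theorem above,
$$B_W=\omega_W\otimes D_W^m=\sO_W(mk-2)\otimes\pi^*B$$
satisfies $N_s$ and has a Koszul section ring. The decompositions
$$H^0(W,B_W^j)=\bigoplus_{a=0}^{j(mk-2)}H^0(X,B^j\otimes N^a)$$
give this ring a second grading, by $a\geq0$. In its Koszul complexes and its bar complex, the parts with $a=0$ are the corresponding complexes of $R(B)$. Moreover $B$ is very ample, being the restriction of $B_W$ to a section of $\pi$. So $B$ satisfies $N_s$ and $R(B)$ is Koszul. The positive powers of $B$ are acyclic by Kodaira vanishing, and Lemma \ref{lem:criteria} applies.

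In general, let $X'$ be a component of $X$ and let $B'=B|_{X'}$. For every complex $F$ we have
$$M(F)|_{X'}\cong M(F|_{X'})\oplus\big(R\Gamma(X\setminus X',F)\otimes\sO_{X'}\big).$$
Thus $\wedge^sM_B|_{X'}$ is a sum of bundles $\wedge^aM_{B'}$ with $a\leq s$. By induction on $s$, the complex $\Phi_B^s(B)|_{X'}$ is a sum of complexes $\Phi_{B'}^a(B')[e]$ with $a\leq s$ and $e\geq0$. So the general case follows from the connected one.
\end{proof}

Next we define the relative syzygies. Let $f:X\to Y$ be a finite morphism to a smooth projective variety. For a complex $F$ on $X$, let $K(F)$ be the fibre of $f^*f_*F\to F$. The evaluation map of $F$ factors through $f^*f_*F$, so there is an exact triangle
\begin{equation}\label{eq:triangle}
f^*M(f_*F)\to M(F)\to K(F).
\end{equation}
For a complex $G$ on $Y$, the projection formula gives
\begin{equation}\label{eq:linear}
K(f^*G\otimes F)\cong f^*G\otimes K(F).
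\end{equation}
The exterior power $\wedge^s$ of a complex is the alternating summand of the $s$-th tensor power of a bounded locally free representative, with the usual sign rule. In characteristic zero it is independent of the representative.

\begin{definition}
For a line bundle $B$ on $X$, set $K_B=K(B)$ and $\Psi_B(F)=K(F)\otimes B$. The \emph{relative syzygy complexes} of $B$ are
$$\sG_{s,j}(B)=f_*(\wedge^sK_B\otimes B^j),\qquad\sH_s(B)=f_*\Psi_B^s(B)\qquad(s\geq0,\ j\geq1).$$
\end{definition}

Their formation commutes with flat base change. For a line bundle $L$ on $Y$, formula \eqref{eq:linear} gives
\begin{equation}\label{eq:twist}
\sG_{s,j}(B\otimes f^*L)=\sG_{s,j}(B)\otimes L^{s+j},\qquad\sH_s(B\otimes f^*L)=\sH_s(B)\otimes L^{s+1}.
\end{equation}
Represent \eqref{eq:triangle}, for $F=B$, by a termwise split exact sequence of bounded complexes of vector bundles, and take the usual filtration of the exterior power. It shows that $f_*(\wedge^sM_B\otimes B^j)$ is an iterated extension of the complexes
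\begin{equation}\label{eq:pieces}
\wedge^tM(f_*B)\otimes\sG_{s-t,j}(B),\qquad0\leq t\leq s,
\end{equation}
the one with $t=0$ being the last quotient.

The next lemma compares absolute and relative syzygies. We will use it in one direction on covers of $X$, and in the other direction on $X$ itself.

\begin{lemma}\label{lem:compare}
Let $f:X\to A$ be a finite morphism to an abelian variety. Let $B_0$ be a line bundle on $X$, let $L$ be ample on $A$, and set $B=B_0\otimes f^*L$. Fix $s\geq0$.
\begin{enumerate}
\item Suppose that $\sG_{a,j}(B_0)$ is GV for all $a<s$ and $j\geq1$, and that $\beta(L)<1/(s+1)$. Then
$$H^i(X,\wedge^sM_B\otimes B^j)\cong H^i(A,\sG_{s,j}(B_0)\otimes L^{s+j})\quad\mbox{for }i,j\geq1.$$
\item Suppose that $\sH_a(B_0)$ is GV for all $a<s$, and that $\beta(L)\leq1/4$. Then
$$H^i(X,\Phi_B^s(B))\cong H^i(A,\sH_s(B_0)\otimes L^{s+1})\quad\mbox{for }i\geq1.$$
\end{enumerate}
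\end{lemma}

\begin{proof}
Both statements are trivial for $s=0$, so let $s\geq1$.

(1) It suffices to show that the complexes \eqref{eq:pieces} with $t\geq1$ are acyclic. Choose a rational number $b$ with $\beta(L)<b<1/(s+1)$, and put $x=b/(1-b)<1/s$. By hypothesis $f_*B_0=\sG_{0,1}(B_0)$ is GV. So Lemma \ref{lem:kernel}, with $c=1$, shows that $M(f_*B)\tw{xL}$ is GV. By Lemma \ref{lem:gv}(1),
$$\big(\wedge^tM(f_*B)\otimes\sG_{s-t,j}(B_0)\big)\tw{txL}$$
is GV. Since $tx<1\leq s-t+j$, formula \eqref{eq:twist} shows that \eqref{eq:pieces} is IT.

(2) We drop the subscript $B$, and put $\Xi(F)=f^*M(f_*F)\otimes B$. By \eqref{eq:triangle} there are exact triangles $\Xi(F)\to\Phi(F)\to\Psi(F)$. The functor $\Phi$ is exact, being an integral functor. By induction we get a morphism $\Phi^s(B)\to\Psi^s(B)$ whose fibre is an iterated extension of the complexes
$$\Psi^{a_k}\,\Xi\,\Psi^{a_{k-1}}\,\Xi\cdots\Xi\,\Psi^{a_0}(B),\qquad k\geq1,\quad k+a_0+\cdots+a_k=s.$$
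It suffices to show that these are acyclic. By \eqref{eq:linear}, we have $f_*\Psi^a\Xi(F)=M(f_*F)\otimes\sH_a(B)$. So the direct image of the displayed complex is $F_k$, where
$$F_0=\sH_{a_0}(B),\qquad F_l=M(F_{l-1})\otimes\sH_{a_l}(B).$$
Every $a_l$ is less than $s$, so $\sH_{a_l}(B)\tw{-L}$ is GV by \eqref{eq:twist}. We claim that $F_l\tw{-\frac12L}$ is GV for all $l$. This is clear for $l=0$. If it holds for $l-1$, then Lemma \ref{lem:kernel}, with $b=1/4$ and $c=1/2$, shows that $M(F_{l-1})\tw{\frac12L}$ is GV. Lemma \ref{lem:gv}(1) then gives the claim for $l$. In particular $F_k$ is IT.
\end{proof}

We can now prove the vanishing theorem.

\begin{theorem}\label{thm:gv}
Let $f:X\to A$ be a finite morphism to an abelian variety, let $N$ be a nef line bundle on $X$, and set $B_0=\omega_X\otimes N$. Then $\sG_{s,j}(B_0)$ and $\sH_s(B_0)$ are GV for all $s\geq0$ and $j\geq1$.
\end{theorem}

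\begin{proof}
We use induction on $s$, for all $X$, $f$, $N$ and $j$ at once. So fix $s\geq0$ and assume the theorem for all smaller values; for $s=0$ this assumption is empty. Fix a very ample line bundle $\Theta$ on $A$, and set $m=n+s+3$.

For $k\geq1$, let $f_k:X_k\to A$ be the base change of $f$ by $k_A$. The morphism $X_k\to X$ is \'etale. Hence $B_0$ pulls back to $B_{0,k}=\omega_{X_k}\otimes N_k$, with $N_k$ nef. By flat base change,
$$\sG_{s,j}(B_{0,k})=k_A^*\sG_{s,j}(B_0),\qquad\sH_s(B_{0,k})=k_A^*\sH_s(B_0).$$

Let $\alpha\in\Pic^0(A)$, put $L=\Theta^{m+1}\otimes\alpha$, and consider
$$B=B_{0,k}\otimes f_k^*L=\omega_{X_k}\otimes\big(N_k\otimes f_k^*(\Theta\otimes\alpha)\big)\otimes(f_k^*\Theta)^m.$$
Since $f_k$ is finite, the middle factor is ample, and $f_k^*\Theta$ is ample and globally generated. By Lemma \ref{lem:twist}, the complexes $\wedge^sM_B\otimes B^j$ and $\Phi_B^s(B)$ are acyclic.

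We have $\beta(L)\leq1/(m+1)\leq1/(s+4)$. Together with the induction hypothesis for $f_k$, this allows us to apply both parts of Lemma \ref{lem:compare}. We find that
$$k_A^*\sG_{s,j}(B_0)\otimes L^{s+j}\quad\mbox{and}\quad k_A^*\sH_s(B_0)\otimes L^{s+1}$$
are acyclic. As $\alpha$ is arbitrary and $\Pic^0(A)$ is divisible, this says that
$$\sG_{s,j}(B_0)\Big\langle\frac{(s+j)(m+1)}{k^2}\,\Theta\Big\rangle\quad\mbox{and}\quad\sH_s(B_0)\Big\langle\frac{(s+1)(m+1)}{k^2}\,\Theta\Big\rangle$$
are IT. The number $m$ does not depend on $k$. Letting $k$ grow, we conclude by Lemma \ref{lem:gv}(2).
\end{proof}

\begin{remark}
One cannot replace GV by IT in the theorem. Let $f$ be a double cover branched along a smooth divisor in $|P^2|$, with $P$ ample. Then $\omega_X=f^*P$ and $f_*\omega_X=\sO_A\oplus P$, so $K_{\omega_X}=\sO_X$. Hence $\sG_{s,1}(\omega_X)=\sO_A\oplus P$ for $s=0,1$.
\end{remark}

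\section{Syzygies of adjoint line bundles}

\noindent In this section we apply the vanishing theorem to prove Theorems \ref{intro:main} and \ref{intro:product}. The variety $X$ is again connected. A smooth variety that is finite over an abelian variety contains no rational curves, so its canonical bundle is nef by the cone theorem.

\begin{theorem}\label{thm:abelian}
Let $f:X\to A$ be a finite morphism to an abelian variety. Let $N$ be nef on $X$, let $L$ be ample on $A$, and set $B=\omega_X\otimes N\otimes f^*L$.
\begin{enumerate}
\item If $\beta(L)<1/(p+2)$, then $B$ satisfies $N_p$.
\item If $\beta(L)\leq1/4$, then $R(B)$ is Koszul.
\end{enumerate}
\end{theorem}

\begin{proof}
The bundle $B$ is ample, and its positive powers are acyclic by Kodaira vanishing. In both cases $\beta(L)<1$. By Theorem \ref{thm:gv} and Lemma \ref{lem:kernel}, some twist of $M(f_*B)$ is GV. So this complex has no cohomology in degree $1$, by Lemma \ref{lem:gv}(3). Thus $f_*B$ is globally generated, and since $f$ is finite, so is $B$.

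Put $B_0=\omega_X\otimes N$. By Theorem \ref{thm:gv}, the complexes $\sG_{s,j}(B_0)\otimes L^{s+j}$ and $\sH_s(B_0)\otimes L^{s+1}$ are acyclic. In case (1), Lemma \ref{lem:compare} then shows that $\wedge^sM_B\otimes B^j$ is acyclic for $s\leq p+1$ and $j\geq1$. In case (2), it shows that $\Phi_B^s(B)$ is acyclic for all $s$. We conclude by Lemma \ref{lem:criteria}.
\end{proof}

Theorem \ref{intro:main} follows, because $\beta(\Theta^m)\leq1/m$.

For the rest of the section let $Y=A\times\nP^r$ with $r\geq1$, and let $q:Y\to A$ be the projection. We write $F(a)$ for the twist of $F$ by the pullback of $\sO_{\nP^r}(a)$. To use Theorem \ref{thm:gv}, we cover $Y$ by an abelian variety.

\begin{lemma}\label{lem:product}
Let $f:X\to Y$ be finite, let $N$ be nef on $X$, and set $B_0=\omega_X\otimes N\otimes f^*\sO_Y(r+1)$. Let $\sG=\sG_{s,j}(B_0)$, with $s\geq0$ and $j\geq1$. Then
\begin{enumerate}
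\item $q_*(\sG(-a))$ is GV for $a\leq r$, and
\item $q_*(\sG(-a))[r]$ is GV for every $a\in\nZ$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose an abelian variety $A'$ of dimension $r$ with a finite morphism $A'\to\nP^r$. Let $\nu:A\times A'\to Y$ be the induced finite flat morphism. After composing $A'\to\nP^r$ with a general automorphism of $\nP^r$, the fibre product $X'=X\times_Y(A\times A')$ is smooth, by Kleiman's theorem \cite{Kleiman}. The relative dualizing sheaf of $\nu$ is $\nu^*\sO_Y(r+1)$. So $B_0$ pulls back to the tensor product of $\omega_{X'}$ and a nef line bundle. By Theorem \ref{thm:gv} and flat base change, $\nu^*\sG$ is GV.

The trace map exhibits $\omega_Y=\sO_Y(-r-1)$ as a direct summand of $\nu_*\sO_{A\times A'}$. Hence $\sG(-a)$ is a direct summand of $\nu_*\nu^*(\sG(r+1-a))$. Let $a\leq r$, and let $\eta$ be an ample class on $A$. Then $\nu^*\sO_Y(r+1-a)+\nu^*q^*\eta$ is ample, so $\nu^*(\sG(r+1-a))\tw{\nu^*q^*\eta}$ is IT. Now Lemma \ref{lem:gv}(4) gives (1).

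In (2) we may assume $a>r$. The $(a-r)$-th power of the irrelevant ideal of $\nP^r$ has a linear resolution of length $r$. Sheafifying, dualizing and twisting it, we get an exact sequence
$$0\to\sO(-a)\to\sO(-r)^{\oplus c_0}\to\cdots\to\sO(-1)^{\oplus c_{r-1}}\to\sO^{\oplus c_r}\to0.$$
So $\sO(-a)[r]$ is an iterated extension of the complexes $\sO(-i)[i]$ with $0\leq i\leq r$. Thus (2) follows from (1).
\end{proof}

The following statement contains Theorem \ref{intro:product}.

\begin{theorem}
Let $f:X\to A\times\nP^r$ be finite and let $N$ be nef on $X$. Let $L$ be ample on $A$ with $\beta(L)<1/(p+2)$, and let $d\geq r+1+\max\{p,1\}$. Then $B=\omega_X\otimes N\otimes f^*(L\boxtimes\sO(d))$ satisfies $N_p$.
\end{theorem}

\begin{proof}
Let $B_0$ be as in Lemma \ref{lem:product}, and put $u=d-r-1$, so that $B=B_0\otimes f^*(L\boxtimes\sO(u))$. The bundle $B_0$ is nef, because its pullback to $X'$ is. Hence $B$ is ample, and its positive powers are acyclic. Set $\sE=f_*B$. Choose a rational number $b$ with $\beta(L)<b<1/(p+2)$, and put $x=b/(1-b)<1/(p+1)$.

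We claim that $M(\sE)$ is an iterated extension of complexes of the form
\begin{equation}\label{eq:blocks}
(q^*F)(-a)[e],\qquad\mbox{with }e\geq0,\quad a\leq e+1,\quad F\tw{xL}\mbox{ GV}.
\end{equation}
Let $M'$ be the fibre of $q^*q_*\sE\to\sE$. As in \eqref{eq:triangle}, there is an exact triangle
$$q^*M(q_*\sE)\to M(\sE)\to M'.$$
By Lemma \ref{lem:product}(1), applied to $\sG_{0,1}(B_0)$, the complex $q_*(\sE(-i))\tw{-L}$ is GV for $0\leq i\leq r$. By Lemma \ref{lem:kernel}, the first term of the triangle therefore has the form \eqref{eq:blocks}, with $a=e=0$. By Beilinson's resolution of the diagonal of $\nP^r$ \cite{Beilinson}, the complex $M'$ is an iterated extension of
$$\big(q^*q_*(\sE\otimes\Omega^i_{\nP^r}(i))\big)(-i)[i-1],\qquad1\leq i\leq r.$$
The Koszul complex gives a left resolution of $\Omega^i_{\nP^r}(i)$ by sums of the bundles $\sO(-1),\dots,\sO(-r-1+i)$. So $q_*(\sE\otimes\Omega^i_{\nP^r}(i))\tw{-L}$ is GV. This proves the claim.

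By the claim and Lemma \ref{lem:gv}(3), $M(\sE)$ has no cohomology in positive degrees. Hence $\sE$ and $B$ are globally generated. In view of Lemma \ref{lem:criteria} and \eqref{eq:pieces}, it remains to show that
$$M(\sE)^{\otimes t}\otimes\sG_{s-t,j}(B)$$
is acyclic for $0\leq t\leq s\leq p+1$ and $j\geq1$. Put $c=s-t+j\geq1$ and $\sG=\sG_{s-t,j}(B_0)$. By the claim, Lemma \ref{lem:gv}(1) and \eqref{eq:twist}, the direct image of this complex on $A$ is an iterated extension of complexes
\begin{equation}\label{eq:last}
F\otimes L^c\otimes q_*(\sG(cu-a))[e],\qquad\mbox{with }e\geq0,\quad a\leq e+t,\quad F\tw{txL}\mbox{ GV}.
\end{equation}
There are two cases.
\begin{enumerate}
\item If $e\geq r$, then $q_*(\sG(cu-a))[e]$ is GV by Lemma \ref{lem:product}(2).
\item If $e\leq r-1$, then $a-cu\leq(r-1)+(p+1)-u\leq r$. So the same complex is GV by Lemma \ref{lem:product}(1).
\end{enumerate}
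Since $tx<1\leq c$, Lemma \ref{lem:gv}(1) shows in both cases that \eqref{eq:last} is IT.
\end{proof}

\section{Examples}

\noindent We close by showing that the bounds in Theorem \ref{intro:main} are optimal, and by describing varieties of general type for which it covers every polarization.

\begin{example}\label{ex:sharp}
Let $f':X'\to A'$ be any finite morphism from a smooth projective variety to an abelian variety, and let $\Theta'$ be ample on $A'$. Let $(E,o)$ be an elliptic curve, and set
$$X=E\times X',\qquad f=\mathrm{id}_E\times f',\qquad\Theta=\sO_E(o)\boxtimes\Theta'.$$
Then $\omega_X\otimes f^*\Theta^{p+2}$ does not satisfy $N_p$, and the section ring of $\omega_X\otimes f^*\Theta^3$ is not Koszul.
\end{example}

\begin{proof}
For $m\geq2$, write $B=\omega_X\otimes f^*\Theta^m=\sO_E(mo)\boxtimes B'$. By the proof of Theorem \ref{thm:abelian}, $B'$ is globally generated. Choose a section $\sigma$ of $B'$ and a point $x'$ where it does not vanish. The maps $v\mapsto v\boxtimes\sigma^j$ embed $R(\sO_E(mo))$ in $R(B)$, and restriction to $E\times\{x'\}$ gives a retraction of graded rings. So the Koszul complexes and the bar complex of the first ring are direct summands of those of the second.

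On an elliptic curve, $K_{m-2,2}(E,\sO_E(mo))\neq0$ by duality \cite{Green}. Hence $N_p$ fails for $m=p+2$. For $m=3$ the first ring is that of a plane cubic, which is not Koszul.
\end{proof}

\begin{example}
Let $f:X\to A$ be a simple cyclic cover of dimension $n\geq4$, of any degree, branched along a smooth ample divisor $D$. Then for \emph{every} ample line bundle $H$ on $X$, the bundle $\omega_X\otimes H^m$ satisfies $N_p$ for $m\geq p+3$. In particular Mukai's conjecture holds for all polarizations of $X$.
\end{example}

\begin{proof}
The reduced preimage of $D$ is a smooth ample divisor on $X$, and it maps isomorphically onto $D$. Applying the Lefschetz theorem on both $A$ and $X$, we see that $f^*:H^2(A,\nZ)\to H^2(X,\nZ)$ is an isomorphism of Hodge structures. Hence $H=f^*\Theta\otimes N$ with $N$ numerically trivial. Since $f$ is finite and surjective, $\Theta$ is ample. Now apply Theorem \ref{intro:main} with the nef bundle $N^m$.
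\end{proof}

\end{document}
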